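# Sharp thresholds for the joint Gaussianity of traces of circular β-ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many traces of the circular β-ensemble of size $n$ are jointly Gaussian in total variation. For $\beta\ne2$ the transition occurs at scale $n^{2/3}$, and we compute its limit profile. For Haar unitary matrices there is a sharp threshold at $n\log\log n/\log n$. Below these thresholds the traces can be coupled to be *equal* to their Gaussian limits with probability tending to one.

## 1. Introduction

Fix $\beta>0$. Let $\theta=(\theta_1,\dots,\theta_n)$ have density $w\propto\prod_{j<l}|e^{i\theta_j}-e^{i\theta_l}|^\beta$, and put
$$p_k=\sum_je^{ik\theta_j},\qquad X_m=(p_1,\dots,p_m).$$
Let $G_1,G_2,\dots$ be independent rotation-invariant complex Gaussians with $E|G_k|^2=2k/\beta$, and put
$$\mathbf G_m=(G_1,\dots,G_m),\qquad d_\beta(n,m)=d_{TV}(X_m,\mathbf G_m).$$
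The distance $d_\beta(n,m)$ is nondecreasing in $m$. It equals the minimum of $P(X_m\neq\mathbf G_m)$ over all couplings.

### Previous results

For fixed $m$, $X_m$ converges in law to $\mathbf G_m$ [J88, DS, JM]. Li [Li] constructed a coupling in which the convergence holds almost surely and in $L^2$, and suggested that it should extend to $m=o(n^{1/3})$. Wasserstein bounds for growing $m$ were given in [DöS, We].

The strongest results we know for growing $m$ are due to Johansson and Lambert [JL], extending [J97].

* For $\beta=2$ and $m\le c\sqrt n/(\log n)^{1/4}$, the distance $d_2(n,m)$ is extremely small. For $m=\lfloor n^\alpha\rfloor$ with $\alpha<1/2$, it is at most $\exp(-(1-o(1))\frac nm\log\frac nm)$.
* The normalized traces are within $O(m^{3/2}/n)$ of a Gaussian vector in the Wasserstein distance $W_2$. They prove this for $\beta=2$ and note that the proof extends to all $\beta$.

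The problem of finding how $d_2(n,m)$ depends on $m$ is attributed in [JL] to Sarnak. Johansson and Lambert ask whether the total variation approximation holds for $m\gg\sqrt n$, and state that they have no conjecture for the threshold at which it fails.

Sharp total variation results are known for a single trace when $\beta=2$ [CJL, Ir], and for fixed linear statistics of β-ensembles on the line [AHMP].

### New results

Throughout, $N=n/m$ and $m_n^*=n\log\log n/\log n$.

**Theorem 1 ($\beta=2$).**

(i) There is an absolute constant $C$ such that, whenever $N\ge3$,
$$d_2(n,m)\le\sqrt m\,\exp\big(-\tfrac12N\log N+CN\log\log N\big).$$

(ii) For every $\epsilon>0$, as $n\to\infty$,
$$d_2(n,m)\to0\ \text{ if } m\le(1-\epsilon)m_n^*,\qquad d_2(n,m)\to1\ \text{ if } m\ge(1+\epsilon)m_n^*.$$

For general $\beta$ and $m\le n$, let $\mathbf G_m^*$ have independent rotation-invariant Gaussian coordinates with variances
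$$s_k=\frac{2k}{\beta+(2-\beta)k/n}\asymp k .$$

**Theorem 2 (all $\beta$).**

(i) For $n\ge2$ and $m\le n$,
$$d_{TV}(X_m,\mathbf G_m^*)\le C_\beta(\log n)^3\frac{m^{5/2}}{n^2},\qquad d_\beta(n,m)\le C_\beta\frac{m^{3/2}}n.$$

(ii) If $\beta\ne2$ and $m^{3/2}/n\to\lambda\in[0,\infty]$, then
$$d_\beta(n,m)\to\operatorname{erf}\Big(\frac{|1-2/\beta|\,\lambda}{2\sqrt6}\Big).$$
In particular, $d_\beta(n,m)\to0$ if and only if $m=o(n^{2/3})$.

The following consequence contains the main theorem of [Li], with a different coupling.

**Corollary 3.** Let $m_n\to\infty$. Suppose that $m_n=o(n^{2/3})$, or that $\beta=2$ and $m_n\le(1-\epsilon)m_n^*$. Then the ensembles of all sizes can be coupled with one sequence $(G_k)$ so that $p_k\to G_k$ almost surely and in $L^2$ for each $k$, and
$$P(p_k=G_k\text{ for all }k\le m_n)\to1 .$$
If $\beta=2$ and $m_n\le m_n^*/4$, one can arrange that almost surely $X_{m_n}=\mathbf G_{m_n}$ for all large $n$.

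We do not determine the critical window in Theorem 1(ii). For $m\le n^\alpha$ with $\alpha<1/2$, the rate in [JL] is better than that of Theorem 1(i).

**Method.** We use the semigroup form of Stein's method [Ba, Gö] and Johansson's change of variables [J88]. As in Malliavin calculus, our vector fields depend on the configuration. For $\beta=2$ the key is an exact identity obtained by adding one particle (Lemma 7), which cancels a Taylor expansion to order almost $N$. Above the threshold, we show that $X_m$ approximately determines the determinant of the matrix, and this yields a test against the Gaussian law.

## 2. Preliminaries

Constants $c,C$ depend only on $\beta$ unless stated otherwise. Integrals and $L^p$ norms on $\mathbb T=\mathbb R/2\pi\mathbb Z$ use normalized measure. We write $|t|$ for the distance from $t$ to $2\pi\mathbb Z$, and $\langle t\rangle=1+m|t|$. Let $\mathcal T_d$ be the trigonometric polynomials of degree at most $d$. The conjugate function $\tilde f$ is defined by the multiplier $-i\operatorname{sgn}k$.

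Put $x(t)=(e^{ikt})_{k=1}^m$, so that $X:=X_m=\sum_jx(\theta_j)$. On $\mathbb C^m$ we write $\partial_k=\partial/\partial y_k$ and $\partial_{-k}=\partial/\partial\bar y_k$. The real directional derivative along $v$ is $\nabla_v$.

### The smoothed density

Fix a smooth even $\kappa:\mathbb R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. Let $K_d(t)=\sum_k\kappa(k/d)e^{ikt}$ and $V_df=K_d*f$. Two summations by parts give, for $d\in\{m,2m,7m\}$ and $|\operatorname{Im}t|\le1/m$,
$$m|K_d(t)|+|K_d'(t)|+|\tilde K_d'(t)|\le Cm^2\langle\operatorname{Re}t\rangle^{-2}.\tag{1}$$
In particular, $V_d$ has bounded norm on $L^1$ and $L^\infty$. Define, also for complex $\theta$,
$$\varrho(t)=\sum_j\big(K_{7m}(t-\theta_j)-1\big),\qquad \mathcal R(\theta)=\frac1m\max(\|\varrho\|_\infty,\|\tilde\varrho\|_\infty).$$
Then
$$\sum_jf(\theta_j)=\int f\,(n+\varrho)\qquad(f\in\mathcal T_{7m}).\tag{2}$$

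Call $\theta\in\mathbb C^n$ *regular* if it is within $1/m$ in $\ell^\infty$ of a real $\theta^0$ with $\mathcal R(\theta^0)\le N$. Applying (2) to translates of the Fejér kernel shows that every arc of length $1/m$ contains at most $CN$ points of such a $\theta^0$. Hence $\sum_j\langle t-\operatorname{Re}\theta_j\rangle^{-2}\le CN$. By (1), for regular $\theta$ and $d,d'\in\{m,2m,7m\}$,
$$\max_j|f(\theta_j)|\le C\|f\|_\infty,\qquad\sum_j|f(\theta_j)|\le Cn\|f\|_1\qquad(f\in\mathcal T_{7m}),\tag{3}$$
$$\sum_j\big\|V_d\big(fK_{d'}'(\cdot-\theta_j)\big)\big\|_\infty\le Cm^2n\|f\|_1\qquad(f\in L^1).\tag{4}$$
For (3) we used $f=K_{7m}*f$.

Let $\Gamma$ be a grid of $100m$ equally spaced points. By Bernstein's inequality, $\|f\|_\infty\le2\max_\Gamma|f|$ for $f\in\mathcal T_{14m}$.

**Lemma 4.** For $n\ge 2$, we have $P(\mathcal R>R)\le Cm\,e^{-cR^2/\log n}$. For $\beta=2$, we have $P(\mathcal R>R)\le Cm\,e^{-cR^2}$.

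*Proof.* Let $f$ be a real trigonometric polynomial of mean zero. For $\beta=2$ we have the classical bound (see [JL, §2])
$$Ee^{\sum_jf(\theta_j)}\le\exp\Big(\sum_{k\ge1}k|\hat f_k|^2\Big).\tag{5}$$
For general $\beta$, let $\Psi(t)=\sum_j\operatorname{Im}\log(1-e^{i(\theta_j-t)})$. The Morris integral [Fo, Ch. 4] and the product formula for the gamma function give, for real $s$,
$$Ee^{s\Psi(t)}=\prod_{j=0}^{n-1}\prod_{l\ge0}\Big(1+\frac{s^2}{4(1+l+j\beta/2)^2}\Big)\le e^{Cs^2\log n}.$$
Since $\sum_jf(\theta_j)=-2\int f'\Psi$, Jensen's inequality yields $Ee^{\sum f(\theta_j)}\le e^{C\|f'\|_1^2\log n}$. Apply these bounds to multiples of $\varrho(t)/m$ and $\tilde\varrho(t)/m$, and take a union bound over $t\in\Gamma$. ∎

### A cutoff

Let $R\ge56$ and let $r\ge1$ be an integer. Convolve $1_{[-3/2,3/2]}$ with $r$ copies of a smooth bump of mass one, scaled to have support $[-\frac1{2r},\frac1{2r}]$. The resulting function $\chi_0$ equals $1$ on $[-1,1]$, vanishes outside $[-2,2]$, and satisfies $|\chi_0^{(j)}|\le(Cr)^j$ for $j\le r$.

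For $a\in\mathbb T$, let $Y=(Y_l)$ list the values on $\Gamma$ of $\varrho/m$ and $\tilde\varrho/m$, computed for the **$n+1$ points** $\theta_1,\dots,\theta_n,a$. Put
$$\chi(\theta,a)=\prod_l\chi_0(Y_l/R).$$
This function is symmetric in its $n+1$ arguments. The extra point changes each $Y_l$ by at most $28$, so
$$1_{\{\mathcal R\le R/2\}}\le\chi\le1_{\{\mathcal R\le5R\}}.$$
By (1), for $|\operatorname{Im}\theta_j|\le1/m$,
$$\|\partial_{\theta_j}Y\|_{\ell^1}+\|\partial_aY\|_{\ell^1}\le Cm.\tag{6}$$

### Integration by parts

Let $g=g_\theta\in\mathcal T_{7m}$ depend smoothly on $\theta$ in an open set, and put $\mathcal V=\sum_jg(\theta_j)\partial_{\theta_j}$. Since $w\in W^{1,1}$, every smooth $f$ with compact support in that set satisfies
$$E[(\mathcal V+\mathcal J)f]=0,\qquad \mathcal J=\mathcal J_0(g)+\sum_j(\partial_{\theta_j}g)(\theta_j).\tag{7}$$
Here $\mathcal J_0(g)=\sum_jg'(\theta_j)+\mathcal V\log w$, and we have
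$$\mathcal J_0(g)=\frac\beta2\int g\,(n+\varrho)\tilde\varrho+\Big(1-\frac\beta2\Big)\int g'\varrho.\tag{8}$$
To check this, write $\mathcal V\log w=\frac\beta4\sum_{j\ne l}(g(\theta_j)-g(\theta_l))\cot\frac{\theta_j-\theta_l}2$. For $g=e^{ikt}$ with $k>0$, both sides of (8) equal
$$\frac{i\beta}2\Big(np_k+\sum_{0<l<k}p_lp_{k-l}\Big)+ik\Big(1-\frac\beta2\Big)p_k .$$
The case $k<0$ follows by conjugation, and both sides vanish for $k=0$.

## 3. Translating the traces

For $a\in\mathbb T$ and $0<\delta<1/2$, put $\sigma_j=\sin\frac{a-\theta_j}2$ and
$$W_\delta=\sum_j\frac{\sigma_j\cos\frac{a-\theta_j}2}{\sigma_j^2+\delta^2},\qquad W_\delta^*=\sum_j\frac{|\sigma_j|}{\sigma_j^2+\delta^2}.$$
Thus $W_\delta$ regularizes $\sum_j\cot\frac{a-\theta_j}2$. Below, $(W,W^*)$ stands for either $(1,1)$ or $(W_\delta,W_\delta^*)$.

**Lemma 5.** There is $c_0>0$ with the following property. Let $56\le R\le c_0N$, $1\le r\le R^2$ and $L\ge1$. Let $u$ be real with $\|u\|_\infty\le11$ and $\|u\|_1\le L/m$, and put $v=\int ux'\in\mathbb C^m$. Then, for smooth $h$,
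$$|E[\chi W\nabla_v^rh(X)]|\le(CRL)^r\,E[1_{\{\mathcal R\le5R\}}W^*|h(X)|].\tag{9}$$
If also $L\le c_0R$, then for $0\le s\le1$,
$$E[1_{\{\mathcal R\le5R\}}W^*|h(X+sv)|]\le e^{CRL}E[1_{\{\mathcal R\le N\}}W^*|h(X)|].\tag{10}$$

*Proof.* We construct a flow of configurations that translates $X$ at velocity $v$ and fixes the point $a$.

*The vector field.* For real $\theta^0$ with $\mathcal R(\theta^0)\le5R$, let
$$\mathcal U=\{\theta\in\mathbb C^n:\|\theta-\theta^0\|_{\ell^\infty}<1/m,\ \|\theta-\theta^0\|_{\ell^1}<R/m\}.$$
Points of $\mathcal U$ are regular, and by (1) they satisfy $\mathcal R\le CR\le N$ if $c_0$ is small. Put
$$\omega(t)=1-\cos(4m(t-a)),\qquad Af=n^{-1}V_m(\omega\varrho f).$$
On both $L^1$ and $L^\infty$ we have $\|A\|\le CR/N\le1/2$. Define
$$\gamma=n^{-1}(1+A)^{-1}V_mu\in\mathcal T_{2m},\qquad g=\omega\gamma\in\mathcal T_{6m}.$$
These are holomorphic in $\theta$, real for real $\theta$, and independent of the choice of $\theta^0$. They satisfy $\|\gamma\|_p\le C\|u\|_p/n$ for $p=1,\infty$.

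For $f\in\mathcal T_m$, the product $f\gamma$ is orthogonal to $\cos(4m(t-a))$. So (2) gives
$$\sum_jf(\theta_j)g(\theta_j)=\int f(n\gamma+\omega\varrho\gamma)=n\int f\,(1+A)\gamma=\int fu .$$
Hence $\mathcal VX=v$.

*Bounds on $\mathcal U$.* By (3), $\|\mathcal V\|_{\ell^\infty}\le C/n$ and $\|\mathcal V\|_{\ell^1}\le CL/m$. Formula (8) extends $\mathcal J_0(g)$ holomorphically, with $|\mathcal J_0(g)|\le CnRm\|g\|_1\le CRL$. Moreover,
$$\partial_{\theta_j}\gamma=n^{-1}(1+A)^{-1}V_m\big(\omega\gamma K_{7m}'(\cdot-\theta_j)\big).$$
By (3) and (4), the sum in (7) is at most $Cm^2\|\gamma\|_1\le CL/N$ in modulus. Thus $|\mathcal J|\le CRL$.

Cauchy's existence theorem now gives a holomorphic trajectory $\theta(s)\in\mathcal U$ of $\mathcal V$, with $\theta(0)=\theta^0$, for complex $|s|\le c_1R/L$. The factor $J_s=\exp\int_0^s\mathcal J(\theta(s'))\,ds'$ satisfies $|J_s^{\pm1}|\le e^{CRL|s|}$.

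Since $|\omega(\theta_j)|\le Cm|\sigma_j|$, we have $|d\sigma_j/ds|\le C|\sigma_j|/N$. For small $c_1$ this gives $\sigma_j(s)=\sigma_j(0)e^{z_j}$ with $|z_j|\le1/10$. Hence $|W(\theta(s))|\le CW^*(\theta^0)$, and $W^*(\theta(s))\asymp W^*(\theta^0)$ for real $s$.

*Proof of (10).* Take $c_0\le c_1$. The real time-$s$ flow maps $\{\mathcal R\le5R\}$ injectively into $\{\mathcal R\le N\}$. It translates $X$ by $sv$ and has Jacobian $J_s$ with respect to $w\,d\theta$. A change of variables gives (10).

*Proof of (9).* Applying (7) $r$ times,
$$E[\chi W\nabla_v^rh(X)]=(-1)^rE\Big[h(X)\,\frac{d^r}{ds^r}\Big|_{s=0}\big((\chi W)(\theta(s))\,J_s\big)\Big].$$
The derivative vanishes when $\mathcal R>5R$. Otherwise, it is unchanged if we replace $\chi$, as a function of $Y$, by its Taylor polynomial of degree $r$ at $Y(\theta^0,a)$.

Consider the disc $|s|\le S:=c_1r/(RL)$, and note that $S\le c_1R/L$. By (6), on this disc the Taylor polynomial is bounded by
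$$\exp\Big(\frac{Cr}R\|Y(\theta(s),a)-Y(\theta^0,a)\|_{\ell^1}\Big)\le\exp\Big(\frac{CrSL}R\Big)\le e^{Cr}.$$
Also $|J_s|\le e^{Cr}$ there. Cauchy's estimate bounds the derivative by $r!\,S^{-r}e^{Cr}W^*\le(CRL)^rW^*$. ∎

## 4. Reduction by Stein's method

Let $I=\mathbb Z\cap(m/2,m]$. Let $X'$ be $X$ with its coordinates in $I$ replaced by those of an independent $\mathbf G_m^*$, and put $\Delta_m=d_{TV}(X,X')$. With $\Delta_0=0$, the triangle inequality gives
$$d_{TV}(X_m,\mathbf G_m^*)\le\sum_{j\ge0}\Delta_{\lfloor m/2^j\rfloor}.\tag{11}$$

For $0<\varepsilon<1$, call a family of smooth functions $H_k:\mathbb C^m\to\mathbb C$, $k\in I$, *admissible* if
$$\sum_{k\in I}|H_k|^2\le C/m,\qquad\|D^jH_k\|\le\big((j+1)/\varepsilon\big)^{j+1}\quad(j\ge1).\tag{12}$$
Here $\|D^j\cdot\|$ is the supremum of $j$-th derivatives along unit vectors. Put
$$\mathcal D(H)=\sum_{k\in I}E\big[p_kH_k(X)-s_k\partial_{-k}H_k(X)\big].$$

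**Lemma 6.** If $56\le R\le c_0N$, then
$$\Delta_m\le2P(\mathcal R>R/2)+Cn^{3/2}\varepsilon+2\sup_{H\text{ admissible}}|\mathcal D(H)|.$$

*Proof.* Every unit vector $v\in\mathbb C^m$ equals $\int ux'$ for $u=2\operatorname{Re}\sum_kv_ke^{-ikt}/(ik)$, and $\|u\|_\infty\le3$. So (9), with $r=1$ and $L=3m$, gives $|E\chi\nabla_vh(X)|\le Cn\|h\|_\infty$. If $Z$ is an independent standard Gaussian vector in $\mathbb R^{2m}$, it follows that
$$d_{TV}(X,X+\varepsilon Z)\le P(\mathcal R>R/2)+Cn^{3/2}\varepsilon.$$
The same bound holds for $X'$, whose law is the product of a marginal of $X$ and a Gaussian with variances bounded below. It therefore suffices to test against $h_\varepsilon=Eh(\cdot+\varepsilon Z)$ with $0\le h\le1$. These functions satisfy $\|D^jh_\varepsilon\|\le(j/\varepsilon)^j$.

Let $P_t$ be the Ornstein–Uhlenbeck semigroup that replaces $y_k$ by $e^{-t}y_k+\sqrt{1-e^{-2t}}\,G_k^*$ for $k\in I$. On real functions its generator is $2\operatorname{Re}\sum_{k\in I}(s_k\partial_{-k}-y_k)\partial_k$. With $H_k=\int_0^\infty\partial_kP_th_\varepsilon\,dt$ we obtain
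$$Eh_\varepsilon(X)-Eh_\varepsilon(X')=2\operatorname{Re}\mathcal D(H).$$
Gaussian integration by parts bounds the gradient of $P_th_\varepsilon$ in the coordinates $I$ by $Ce^{-t}(m(1-e^{-2t}))^{-1/2}$. This gives the first bound in (12). The second follows from $\partial_kP_t=e^{-t}P_t\partial_k$. ∎

## 5. Proof of Theorem 2

For the first bound we may assume that $n$ is large and $m\le n^{4/5}$. Take $r=1$, $a=0$, $\varepsilon=n^{-4}$ and $R=C_1\log n$. By Lemma 4 we can choose $C_1$ so that $P(\mathcal R>R/2)\le n^{-12}$. We work on $\{\mathcal R<6R\}$.

Put $\varrho_1=V_{2m}\varrho$ and $A_0f=n^{-1}V_m(\varrho f)$. Then $\|A_0\|\le CR/N$ on $L^1$ and $L^\infty$. For $u$ in the complex span of $\{e^{ikt}:k\in I\}$, define
$$g_1=-n^{-2}V_{2m}(u\varrho_1),\qquad g_2=-(1+A_0)^{-1}A_0g_1,\qquad g=\frac un+g_1+g_2.$$
Write $\mathcal V_u$ and $\mathcal J_u$ for the objects in (7). Both are linear in $u$.

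We have $(1+A_0)(g_1+g_2)=g_1$. So for $f\in\mathcal T_m$, (2) gives
$$\sum_jf(\theta_j)g(\theta_j)=\int fu+\frac1n\int fu(\varrho-\varrho_1)=\int fu.$$
In particular,
$$\mathcal V_{e^{ikt}}[h(X)]=-ik\,\partial_{-k}h(X).\tag{13}$$

We claim that, for $u=\sum_{k\in I}u_ke^{ikt}$,
$$\mathcal J_u=\sum_{k\in I}\frac{ik}{s_k}u_kp_k+O(\mathcal E),\qquad \mathcal E=R^3mN^{-2}\|u\|_2.\tag{14}$$

Note that $\|g_1\|_1\le CR\|u\|_1/(nN)$ and $\|g_2\|_1\le CR^2\|u\|_1/(nN^2)$. By (8),
$$\mathcal J_0(u/n)=\sum_k\frac{ik}{s_k}u_kp_k+\frac\beta{2n}\int u\varrho\tilde\varrho,$$
$$\mathcal J_0(g_1)=-\frac\beta{2n}\int u\varrho_1\tilde\varrho_1+O(\mathcal E),\qquad\mathcal J_0(g_2)=O(\mathcal E).$$
The two integrals are equal, since for $u=e^{ikt}$ each is $i\sum_{0<l<k}p_lp_{k-l}$. So they cancel.

It remains to bound the sum in (7). Direct differentiation gives
$$\sum_j(\partial_{\theta_j}g_1)(\theta_j)=-\frac1{n^2}\sum_{k\in I}u_kp_k\sum_l il\,\kappa\Big(\frac l{2m}\Big)\kappa\Big(\frac{k-l}{2m}\Big).$$
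This is $O(N^{-2}\|u\|_2\|\varrho\|_2)=O(\mathcal E)$. Next,
$$\partial_{\theta_j}g_2=-(1+A_0)^{-1}\big[(\partial_{\theta_j}A_0)(g_1+g_2)+A_0\partial_{\theta_j}g_1\big],$$
so (4) gives
$$\sum_j\|\partial_{\theta_j}g_2\|_\infty\le Cm^2\|g_1+g_2\|_1+C\frac RN\frac{m^2}n\|u\|_1=O(\mathcal E).$$
This proves (14).

Now let $H$ be admissible. Apply (7) with $u=\frac{s_k}{ik}e^{ikt}$ and $f=\chi H_k(X)$, and sum over $k\in I$. At each configuration the error in (14) is a linear functional of $u$. By (12), the summed error is therefore at most $CR^3mN^{-2}m^{-1/2}$.

The terms containing $\mathcal V_u\chi$, and the error from replacing $\chi$ by $1$, vanish on $\{\mathcal R\le R/2\}$ and are at most $Cn^2\varepsilon^{-2}$ elsewhere. By (13) and (14),
$$|\mathcal D(H)|\le CR^3m^{5/2}n^{-2}+Cn^{-2}.$$
Lemma 6 and (11) give the first bound in (i).

Put $\alpha_k=(2/\beta-1)k/n$. Under the law of $\mathbf G_m$, the log-likelihood ratio of $\mathbf G_m^*$ to $\mathbf G_m$ is
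$$\mathcal L=\sum_{k\le m}\big(\log(1+\alpha_k)-\alpha_k\xi_k\big),$$
where the $\xi_k$ are independent standard exponentials. Pinsker's inequality gives $d_{TV}(\mathbf G_m^*,\mathbf G_m)\le Cm^{3/2}/n$. This proves the second bound in (i), which is trivial for $m>n^{2/3}$. It also proves (ii) for $\lambda=0$.

For $0<\lambda<\infty$ we have $\sum\alpha_k^2\to\sigma^2:=(1-2/\beta)^2\lambda^2/3$ and $\max|\alpha_k|\to0$. Hence $\mathcal L$ converges in law to a normal variable with mean $-\sigma^2/2$ and variance $\sigma^2$. Therefore
$$d_{TV}(\mathbf G_m^*,\mathbf G_m)=E(1-e^{\mathcal L})_+\to\operatorname{erf}\big(\sigma/\sqrt8\big).$$
Since $d_{TV}(X_m,\mathbf G_m^*)\to0$, this proves (ii) for finite $\lambda$. The case $\lambda=\infty$ follows by monotonicity in $m$. ∎

## 6. The upper bound for β = 2

In this section and the next, $\beta=2$. Thus $s_k=k$, and $\mathbf G^*_m$ has the law of $\mathbf G_m$.

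### 6.1 An exact identity

For smooth functions $\psi(\theta,a)$ and $Q(t,y)$, define
$$\Lambda_\psi(Q)=E\ \mathrm{p.v.}\!\int\psi(\theta,a)\Big[(\partial_tQ)(a,X+x(a))-Q(a,X+x(a))\sum_j\cot\frac{a-\theta_j}2\Big]da .$$

**Lemma 7.** If $\psi$ is symmetric in its $n+1$ arguments and $Q(\cdot,y)\in\mathcal T_n$ for every $y$, then $\Lambda_\psi(Q)=0$.

*Proof.* Take distinct $t_0,\dots,t_n\in\mathbb T$ and put $y=\sum_jx(t_j)$. The periodic meromorphic function
$$t\mapsto Q(t,y)\prod_{j=0}^n\Big(2\sin\frac{t-t_j}2\Big)^{-2}$$
tends to zero as $\operatorname{Im}t\to\pm\infty$. So its residues in one period sum to zero. Multiplying this relation by $\prod_{j<l}|e^{it_j}-e^{it_l}|^2$ gives
$$\sum_{j=0}^nw\big((t_l)_{l\ne j}\big)\Big[\partial_tQ(t_j,y)-Q(t_j,y)\sum_{l\ne j}\cot\frac{t_j-t_l}2\Big]=0.$$
Multiply by $\psi$ and integrate over $\{\min_{j\ne l}|t_j-t_l|>\epsilon\}$. By symmetry the $n+1$ integrals are equal, so each vanishes.

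In the term containing $\cot\frac{t_0-t_l}2$, dropping all constraints except $|t_0-t_l|>\epsilon$ changes the integral by $O(\epsilon\log(1/\epsilon))$. Letting $\epsilon\to0$ proves the lemma. ∎

For an admissible family, put
$$H(t,y)=\sum_{k\in I}H_k(y)e^{ikt},\qquad F(t,y)=H(t,y-x(t)).$$
By (12), $\|H(\cdot,y)\|_1\le Cm^{-1/2}$ and $|H|\le C$. The same bounds, multiplied by $m$, hold for $\partial_tH$.

We have $F(a,X+x(a))=H(a,X)$, and
$$\int(\partial_tF)(a,X+x(a))\,da=\sum_{k\in I}ik\,\partial_{-k}H_k(X).$$
Also $\mathrm{p.v.}\int e^{ika}\cot\frac{a-\theta_j}2\,da=ie^{ik\theta_j}$ for $k>0$. Hence
$$\Lambda_1(F)=-i\,\mathcal D(H).\tag{15}$$
We now approximate $F$ by a function to which Lemma 7 applies.

### 6.2 The approximation

We prove the bound of Theorem 1(i) for $\Delta_m$ first. We may assume that $N$ is large and $\log m\le N\log N$, since otherwise the bound is trivial. Put
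$$q=\lceil N\log N\rceil,\qquad r=\Big\lfloor N-\frac{2N}{\log N}\Big\rfloor,\qquad R=C_1\sqrt q,$$
$$L_0=\log^3N,\qquad\varepsilon=e^{-4q},\qquad\delta=e^{-N^3}.$$
Then $n\le e^{2q}$. By Lemma 4 we can choose $C_1\ge1$ so that $P(\mathcal R>R/2)\le e^{-20q}$. For large $N$ we have $56\le R\le c_0N$, $r\le R^2$ and $L_0\le c_0R$.

Let $d=\lceil m/\log^2N\rceil$, and let $\eta$ be the Jackson kernel
$$\eta=\frac{f_d^{\,q}}{\int f_d^{\,q}},\qquad f_d(t)=\Big(\frac{\sin(dt/2)}{d\sin(t/2)}\Big)^2\le\Big(\frac\pi{d|t|}\Big)^2 .$$
Its degree is $q(d-1)\le2n/\log N\le n-rm$. Hence $\|\eta'\|_1\le n$ and $\int f_d^{\,q}\ge1/(2n+1)$. It follows that, for $m|t|\ge L_0$,
$$\eta(t)+|\eta'(t)|\le Cn^2\Big(\frac{\pi\log^2N}{m|t|}\Big)^{2q-2}\le e^{-20q}\Big(\frac{L_0}{m|t|}\Big)^r.\tag{16}$$

Define
$$Q(t,y)=\int\eta(t-b)\sum_{j<r}\frac{(-1)^j}{j!}\big(\nabla^j_{x(t)-x(b)}H\big)(t,y-x(b))\,db .$$
Its degree in $t$ is at most $\deg\eta+rm\le n$. So $\Lambda_\chi(Q)=0$ by Lemma 7, and
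$$\Lambda_1(F)=\Lambda_{1-\chi}(F)+\Lambda_\chi(F-Q).\tag{17}$$
For $f\in C^1(\mathbb T)$ we have $|\mathrm{p.v.}\int f(a)\cot\frac{a-\theta_j}2da|\le C\|f'\|_\infty$. With (6) and (12), this gives
$$|\Lambda_{1-\chi}(F)|\le Cn^3\varepsilon^{-2}P(\mathcal R>R/2)\le e^{-q}.$$

Replacing the cotangent in such a principal value by its $\delta$-regularization changes it by at most $C\delta\|f'\|_\infty$. For $f(a)=\chi\cdot(F-Q)(a,X+x(a))$, (6) and (12) give $\|f'\|_\infty\le e^{Cqr}$. So in $\Lambda_\chi(F-Q)$ we may replace the sum of cotangents by $W_\delta$, with error at most $e^{-q}$.

### 6.3 The remainder

For $a,b\in\mathbb T$ put $v=x(a)-x(b)$. For a smooth function $f$ on $\mathbb C^m$, write
$$S_kf=f(X)-\sum_{j<k}\frac{(-1)^j}{j!}\nabla_v^jf(X+v)=\frac{(-1)^k}{(k-1)!}\int_0^1s^{k-1}\nabla_v^kf(X+sv)\,ds.$$
Let $h_a=H(a,\cdot)$ and $\dot h_a=\partial_tH(a,\cdot)$. At $(t,y)=(a,X+x(a))$, the definitions give
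$$F-Q=\int\eta(a-b)\,S_rh_a\,db,$$
$$\partial_t(F-Q)=\int\Big[\eta'(a-b)\,S_rh_a+\eta(a-b)\big(S_r\dot h_a-S_{r-1}\nabla_{x'(a)}h_a\big)\Big]db.$$

Put $L=\max(L_0,m|a-b|)$. We have $v=\int ux'$, where $u$ is $\pm2\pi$ times the indicator of the shorter arc between $a$ and $b$. Also $v_1:=x'(a)/m=\int u_1x'$ with $u_1=K_m(\cdot-a)/m$. For $\lambda\in[-1,1]$, the function $u+\lambda u_1$ satisfies the hypotheses of (9), with $2L$ in place of $L$.

Bernstein's inequality $|P'(0)|\le r\max_{[-1,1]}|P|$ applies to the polynomial $P(\lambda)=E[\chi\nabla_{v+\lambda v_1}^rh(X)]$. So the bound (9), with $W=1$, also holds for $\nabla_v^{r-1}\nabla_{v_1}$ in place of $\nabla_v^r$.

Put $\epsilon_0=(CRL_0/r)^r$ with $C$ large, and
$$M(W^*,f)=\sup_{0\le s\le1}E[1_{\{\mathcal R\le5R\}}W^*|f(X+sv)|].$$
Applying these bounds to the translates $h=f(\cdot+sv)$, we obtain
$$|E[\chi WS_rf]|\le\epsilon_0(L/L_0)^rM(W^*,f),$$
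$$|E[\chi S_{r-1}\nabla_{x'(a)}f]|\le m\,\epsilon_0(L/L_0)^rM(1,f).$$
We integrate these estimates over $a$ and $b$, in two regions.

*The region $m|a-b|>L_0$.* Use (16), the bounds $|H|\le C$ and $|\partial_tH|\le Cm$, and $\int W_\delta^*\,da\le Cn\log(1/\delta)$. The contribution is at most $C\epsilon_0e^{-20q}nN^3\le\epsilon_0$.

*The region $m|a-b|\le L_0$.* Here (10) removes the translation by $sv$, at the cost of a factor $e^{CRL_0}\le e^N$. After integrating in $b$, the contribution is at most
$$Ce^N\epsilon_0\,E\Big[1_{\{\mathcal R\le N\}}\int\big((n+W_\delta^*)|H(a,X)|+|\partial_tH(a,X)|\big)da\Big].$$
Applying (3) to translates of $H(\cdot,X)$ gives, on $\{\mathcal R\le N\}$,
$$\int W_\delta^*|H(a,X)|\,da\le Cn\log(1/\delta)\|H(\cdot,X)\|_1 .$$
So this contribution is at most $Ce^N\epsilon_0\,nN^3m^{-1/2}$.

Combining (15), (17) and Lemma 6,
$$\Delta_m\le Ce^{-q}+Ce^NN^4\epsilon_0\sqrt m .$$
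Finally,
$$\log\epsilon_0=r\big(-\tfrac12\log N+O(\log\log N)\big)=-\tfrac12N\log N+O(N\log\log N).$$
This proves the bound of Theorem 1(i) for $\Delta_m$.

In the $j$-th term of (11), the ratio $N$ is replaced by a ratio at least $2^jN$. The terms therefore decay faster than geometrically, and Theorem 1(i) follows.

For $m=\lfloor(1-\epsilon)m_n^*\rfloor$ we have $N\log N\sim(\log n)/(1-\epsilon)$, so the bound tends to zero. By monotonicity, this proves the first half of Theorem 1(ii). ∎

## 7. The lower bound for β = 2

By monotonicity we may take $m=\lceil(1+\epsilon)m_n^*\rceil$, so that $N\log N\sim(\log m)/(1+\epsilon)$. Fix $\tau\in(0,1/4)$ with
$$\frac{1+2\tau}{1-2\tau}<1+\epsilon.$$
Constants may now depend on $\tau$, and $n$ is large.

Fix a smooth $\phi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1-\tau]$ and $0$ on $[1,\infty)$. Put $\phi_k=\phi(k/m)$ and $\ell(z)=\sum_{k\ge1}\phi_kz^k/k$. With $z=e^{it}$, define the following functions of $t$:
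$$\mathsf a=e^{\ell(1/z)-\ell(z)},\qquad\mathsf b=e^{\ell(z)+\ell(1/z)},\qquad\mathsf c=1/\mathsf b,\qquad\zeta=-\mathsf a/z.$$
Our test statistic is
$$\Phi(y)=\int e^{int}\exp\Big(\sum_{k\le m}\frac{\phi_k}k\big(\bar y_ke^{ikt}-y_ke^{-ikt}\big)\Big)dt .$$
It satisfies $|\Phi(X)|=|T|$, where
$$T=\int\prod_j\zeta(\theta_j-t)\,dt=(-1)^ne^{-i\sum_j\theta_j}\,\Phi(X).$$
We show that $T$ concentrates around a mean much larger than the typical size of $\Phi(\mathbf G_m)$.

### 7.1 Analytic estimates

Let $t=\xi+i\nu$ with $|\xi|\le\pi$ and $B:=e^{m|\nu|}\le N$. We claim that
$$|\zeta(t)^{-1}-1|+m^{-2}|\mathsf b(t)|+m^2|\mathsf c(t)-(2-2\cos t)|\le e^{CB}\langle\xi\rangle^{-2}.\tag{18}$$

For $|\xi|\le1/m$, this follows from
$$|\ell(z^{\pm1})-\log m|\le C+\sum_{k\le m}|z^{\pm k}-1|/k\le CB.$$

For $|\xi|>1/m$, put $f(z)=\ell(z)+\log(1-z)$. Then $(1-z)^4zf'(z)$ is a polynomial whose coefficients are fourth differences of $(\phi_k)$. They are $O(m^{-4})$ and vanish unless $m/2\le k\le m+4$. The segment from $0$ to $z$ stays at distance at least $|\xi|/\pi$ from $1$. Integrating along it, and likewise for $1/z$, gives $|f(z^{\pm1})|\le CB(m|\xi|)^{-4}$. Now (18) follows from $c|\xi|\le|1-z^{\pm1}|\le CB|\xi|$ and
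$$\zeta=e^{f(1/z)-f(z)},\qquad\mathsf c=(1-z)(1-1/z)\,e^{-f(z)-f(1/z)}.$$

Shifting contours to $B=N$ in (18) gives, for $|j|\ge n$,
$$|\hat{\mathsf b}_j|\le e^{CN}m\,N^{-|j|/m},\qquad|\hat{\mathsf c}_j|\le e^{CN}m^{-3}N^{-|j|/m}.\tag{19}$$

We also need a lower bound. Write $e^{\ell(z)}=\sum_j\pi_jz^j$. Then $\pi_j\ge0$, $\pi_j=1$ for $j\le(1-\tau)m$, and $j\pi_j=\sum_{k=1}^j\phi_k\pi_{j-k}$. Keeping only the terms with $(1-2\tau)m\le k\le(1-\tau)m$, induction gives
$$\pi_j\ge\Big(\frac{\tau}{4N}\Big)^{\lceil j/((1-2\tau)m)\rceil}\qquad(j\le2n).$$
Therefore
$$\hat{\mathsf b}_n=\sum_{j\ge0}\pi_j\pi_{n+j}\ge e^{-CN}m\,N^{-N/(1-2\tau)}.\tag{20}$$

### 7.2 The statistic under the Gaussian law

A Gaussian computation gives
$$E|\Phi(\mathbf G_m)|^2=e^{-2\sum\phi_k^2/k}\int e^{int}\exp\Big(\sum_k\frac{\phi_k^2}k(e^{ikt}+e^{-ikt})\Big)dt.$$
We have $\sum\phi_k^2/k=\log m+O(1)$. Expanding the exponential and using $0\le\phi_k^2\le\phi_k$, we see that the integral is at most $\hat{\mathsf b}_n$. By (19),
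$$E|\Phi(\mathbf G_m)|^2\le e^{CN}m^{-1}N^{-N}.\tag{21}$$

### 7.3 The mean of $T$

Let $D_n$ denote the $n\times n$ Toeplitz determinant. Rotation invariance and Heine's identity give
$$ET=D_n(\zeta)=(-1)^nD_n(\mathsf a/z).$$
Put $\mathsf K_{ij}=\sum_{l\ge1}\hat{\mathsf b}_{i+l}\hat{\mathsf c}_{-j-l}$ for $i,j\ge0$, and let $\Pi$ be the projection onto the indices greater than $n$. We use two exact formulas. The first is the Geronimo–Case–Borodin–Okounkov formula ([BO]; [BW, Theorems 1.1 and 1.2]):
$$D_{n+1}(\mathsf a)=e^{-\sum\phi_k^2/k}\det(1-\Pi\mathsf K\Pi).$$
The second is [BW, Theorem 1.3]: if $D_{n+1}(\mathsf a)\ne0$, then
$$(-1)^nD_n(\mathsf a/z)=D_{n+1}(\mathsf a)\,\big[(1-\mathsf K\Pi)^{-1}(\hat{\mathsf b}_j)_{j\ge0}\big]_n .$$

The operator $\Pi\mathsf K\Pi$ is a product of two Hankel matrices. By (19), their Hilbert–Schmidt norms are at most $e^{CN}m^2N^{-N}$ and $e^{CN}m^{-2}N^{-N}$. Its trace norm thus tends to zero, and $|D_{n+1}(\mathsf a)|\ge c/m$.

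Also by (19), $|\mathsf K_{ij}|\le e^{CN}m^{-1}N^{-(i+j)/m}$ for $i,j\ge n$. So on sequences indexed by $i\ge n$, with norm $\sup_iN^{i/m}|y_i|$, the operator $\mathsf K\Pi$ has norm at most $e^{CN}N^{-2N}$. By the Neumann series, the bracket above equals $\hat{\mathsf b}_n+O(e^{CN}mN^{-3N})$. With (20), we conclude that
$$|ET|\ge e^{-CN}N^{-N/(1-2\tau)}.\tag{22}$$

### 7.4 The variance of $T$

We use an Efron–Stein type inequality for determinantal processes, and include its short proof. If $S$ is a bounded symmetric function of $\theta$, and each $S_j$ is bounded and does not depend on $\theta_j$, then
$$\operatorname{Var}S\le\sum_jE|S-S_j|^2.\tag{23}$$

To see this, let $\Omega$ be the normalized Vandermonde determinant, so that $|\Omega|^2=w$. Let $\Pi_j$ be the orthogonal projection, in the variable $\theta_j$, onto the span of $1,e^{i\theta_j},\dots,e^{i(n-1)\theta_j}$. On antisymmetric functions, $\prod_j\Pi_j$ is the projection onto $\Omega$. Moreover $1-\prod_j\Pi_j\le\sum_j(1-\Pi_j)$, and $(1-\Pi_j)(S_j\Omega)=0$. Hence
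$$\operatorname{Var}S=\Big\|\Big(1-\prod_j\Pi_j\Big)(S\Omega)\Big\|^2\le\sum_j\big\|(1-\Pi_j)\big((S-S_j)\Omega\big)\big\|^2,$$
which gives (23).

Let $T_j$ be defined like $T$, with the $j$-th factor omitted. Then
$$T-T_j=\int\big(1-\zeta(\theta_j-t)^{-1}\big)\prod_l\zeta(\theta_l-t)\,dt .$$
Shift the contour to $t=\xi+i\nu$ with $e^{m\nu}=\sqrt N$. There the product has modulus $N^{-N/2}e^{Z(\xi)}$, where
$$Z(\xi)=-\sum_k\frac{2\phi_k\sinh(k\nu)}k\operatorname{Re}(p_ke^{-ik\xi}).$$
Since $\sinh(k\nu)\le k\sqrt N/m$ for $k\le m$, (5) gives $Ee^{4Z(\xi)}\le e^{CN}$.

Put $\mathcal N(\xi)=\sum_j\langle\xi-\theta_j\rangle^{-2}$. Its mean is at most $CN$, and by (23) so is its variance. By (23), (18) and two applications of Cauchy–Schwarz,
$$\operatorname{Var}T\le e^{CN}N^{-N}m^{-1}\int E\big[\mathcal N(\xi)e^{2Z(\xi)}\big]d\xi\le e^{CN}m^{-1}N^{-N}.\tag{24}$$

### 7.5 Conclusion

Test the two laws on the set $\{|\Phi|\ge|ET|/2\}$. Chebyshev's inequality, with (21), (22) and (24), gives
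$$1-d_2(n,m)\le\frac{4\big(\operatorname{Var}T+E|\Phi(\mathbf G_m)|^2\big)}{|ET|^2}\le\frac{e^{CN}}m\,N^{N(1+2\tau)/(1-2\tau)}.$$
This tends to zero by the choice of $\tau$, which completes the proof of Theorem 1. ∎

## 8. Proof of Corollary 3

We adapt the usual proof of Skorokhod's representation theorem. For each $j$, partition $\mathbb C^j$ into finitely many cells of positive $\mathbf G_j$-probability. Choose them so that all cells have diameter at most $1/j$, except for one cell of probability at most $2^{-j}$.

Since $d_\beta(n,m_n)\to0$, we can let $j=j_n\le m_n$ tend to infinity so slowly that the following hold for large $n$ and every cell $A$.

* $P(X_j\in A)\ge(1-1/j)P(\mathbf G_j\in A)$.
* The laws of $X_{m_n}$ given $X_j\in A$ and of $\mathbf G_{m_n}$ given $\mathbf G_j\in A$ are within $1/j$ in total variation.

Take a single uniform variable $U$ on $[0,1]$, independent of $(G_k)$. If $U\le1-1/j_n$ and $\mathbf G_{j_n}\in A$, sample the $n$-th ensemble conditioned on $X_{j_n}\in A$, with $X_{m_n}$ maximally coupled to $\mathbf G_{m_n}$. If $U>1-1/j_n$, sample it from the remaining part of its law, which is a nonnegative measure by the first property.

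Then $P(X_{m_n}\ne\mathbf G_{m_n})\le2/j_n$. By Borel–Cantelli, almost surely $\mathbf G_j$ lies in the exceptional cell for only finitely many $j$. Since $U<1$ almost surely, $p_k\to G_k$ almost surely for each $k$. As $E|p_k|^2\to2k/\beta$ [JM], the convergence also holds in $L^2$.

If $\beta=2$ and $m_n\le m_n^*/4$, Theorem 1(i) gives $d_2(n,m_n)\le n^{-3/2+o(1)}$. This is summable, so maximal couplings and Borel–Cantelli give the last claim. ∎
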